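# The admissible unitary dual of the infinite-dimensional p-adic classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the admissible unitary representations, in Olshanski's sense, of the infinite-dimensional general linear, symplectic, orthogonal and unramified unitary groups over a non-Archimedean local field. Every irreducible one is either induced from the stabilizer of a lattice or, up to a character, a theta lift from a compact group. The groups are of type I on this class of representations. As consequences we determine all spherical functions and prove Neretin's conjecture on spherical characters over finite fields.

## 1. Results

### 1.1. Background

Over ℝ and ℂ, the natural class of representations of an infinite-dimensional classical group is Olshanski's class of admissible representations [O1]. Nessonov [Nes] classified them for GL(∞), Sp(2∞) and O(2∞). Okounkov [Ok] solved the analogous problem for the infinite symmetric group.

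Neretin introduced the p-adic Hua measures [N1] as part of a p-adic counterpart of this theory. He noted there (§1.8) that the representations of infinite-dimensional p-adic classical groups were not understood. The strongest earlier results known to me are the following.

- Nazarov [Naz] studied the Weil representation and its semigroup. Neretin [N2] constructed semigroups of double cosets.
- Neretin [N3], building on Tsankov [T], classified the unitary representations of the integral group GL(∞, ℤ_p) for p ≠ 2.
- Bufetov and Qiu [BQ] classified ergodic measures on infinite p-adic matrices, that is, spherical functions of motion groups. Assiotis [A] decomposed the Hua measures accordingly.
- For the group of continuous automorphisms of 𝔽_q((t)), Neretin [N4] obtained an upper bound on the unitary dual and conjectured that its continuous parameter is quantized.

For the classical groups over the p-adic field itself, I know of no earlier classification, even of the spherical representations. We give the complete classification.

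### 1.2. The groups

Let $F$ be a non-Archimedean local field with integers $\mathcal O$, uniformizer $\varpi$ and residue field of order $q$. We consider four cases.

| case | $E$ | $\epsilon$ |
|---|---|---|
| GL | $F\times F$ | $1$ |
| Sp | $F$ | $-1$ |
| O | $F$ | $1$ |
| U | the unramified quadratic extension of $F$ | $1$ |

Outside case GL we assume $\operatorname{char}F\ne2$. The residue characteristic is arbitrary. Let $R$ be the ring of integers of $E$. Let $c\mapsto\bar c$ be the standard involution of $E/F$, and let $*$ denote conjugate transpose.

Let $V$ be the free $E$-module on $e_1,f_1,e_2,f_2,\dots$. It carries the form, linear in the first variable, with
$$\langle y,x\rangle=\epsilon\overline{\langle x,y\rangle},\qquad \langle e_i,f_j\rangle=\delta_{ij},\qquad \langle e_i,e_j\rangle=\langle f_i,f_j\rangle=0 .$$
Let $V_n$ be the sum of the first $n$ hyperbolic planes, $G_n$ its isometry group, and $G=\bigcup G_n$. Let $L$ be the $R$-span of the basis and put $L^n=L\cap V_n^\perp$. Let $K$ be the stabilizer of $L$, and $K^n\subset K$ the pointwise stabilizer of $V_n$. Let $w_j\in K$ send $e_j\mapsto f_j$, $f_j\mapsto\epsilon e_j$ and fix the other planes.

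In case GL, the action on $Y=(1,0)V$ identifies $(G,K)$ with $(\mathrm{GL}(\infty,F),\mathrm{GL}(\infty,\mathcal O))$.

In the other cases put $Y=\operatorname{span}(f_i)$ and $Y'=\operatorname{span}(e_i)$. The stabilizer $\mathsf P$ of $Y'$ consists of the products $m(g)n(b)$, where:

- $m(g)$, for $g\in\mathrm{GL}(Y)=\mathrm{GL}(\infty,E)$, acts by $g$ on $Y$ and by $g^{*-1}$ on $Y'$;
- $n(b)$, for a finitely supported matrix $b=-\epsilon b^*$, fixes $Y'$ pointwise and sends $f_j\mapsto f_j+\sum_i b_{ij}e_i$.

Representations $(\pi,H)$ are unitary, separable, and strongly continuous on each $G_n$. Write $H^n$ for the space of $K^n$-fixed vectors. The representation is **admissible** if $\bigcup H^n$ is dense.

### 1.3. Two series of representations

**Lattice series.** A *lattice of level $n$* is a submodule $\Lambda=\Lambda_n\oplus L^n$, where $\Lambda_n$ is a compact open $R$-submodule of $V_n$. It then also has every larger level.

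A vector $a$ is *integral* if $\langle a,a\rangle=c+\epsilon\bar c$ for some $c\in R$. A lattice is *integral* if its vectors are integral and $\Lambda\subset\Lambda^\vee=\{x:\langle x,\Lambda\rangle\subset R\}$.

For integral $\Lambda$, let $G_\Lambda$ be its stabilizer and put
$$Q_\Lambda=\{g\in G:(g-1)\Lambda^\vee\subset\Lambda\}.$$
This is the kernel of the action of $G_\Lambda$ on the finite module $\Lambda^\vee/\Lambda$. A representation $\sigma$ of the finite group $G_\Lambda/Q_\Lambda$ gives the representation $\operatorname{Ind}_{G_\Lambda}^G\sigma$.

In case GL, the orbits of integral lattices correspond to finite $\mathcal O$-modules $M$, and $G_\Lambda/Q_\Lambda=\operatorname{Aut}M$ (see §4.1).

**Theta series.** In case GL, let $X$ be the restricted product of countably many copies of $F$ with respect to $\mathcal O$. Normalize Haar measure by $\operatorname{vol}(\mathcal O^{\mathbb N})=1$. Regard $X^k=\operatorname{Hom}(\mathcal O^k,X)$ as a space of $\infty\times k$ matrices. On $L^2(X^k)$ put
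$$\omega_k(g)\varphi(x)=|\det g|^{-k/2}\varphi(g^{-1}x).$$
For a unitary representation $(\tau,\mathcal E)$ of $\mathrm{GL}_k(\mathcal O)$, let $\theta_k(\tau)$ be the resulting representation of $G$ on
$$\{\varphi\in L^2(X^k,\mathcal E):\ \varphi(x\gamma^{-1})=\tau(\gamma)\varphi(x)\text{ for all }\gamma\}.\tag{1}$$

In the other cases, form $X$ and $\omega_k$ over $E$. Call $\beta$ *even* if $\beta=c-\epsilon c^*$ with $c\in\mathrm{Mat}_k(R)$. A *datum of rank $k$* is an even $\beta\in\mathrm{GL}_k(R)$, where $k$ is required to be even in case Sp.

The group $\mathrm{GL}_k(R)$ acts on data by $\gamma\beta\gamma^*$, with compact stabilizer $\Gamma_\beta$. By the classification of unimodular forms, the orbits are:

- U: one for each $k\ge0$;
- O: one for each even $k\ge 0$;
- Sp: one for $k=0$, and two (split and nonsplit) for each even $k>0$.

Fix a character $\psi$ of $F$ with conductor $\mathcal O$, and put $\psi_\beta(s)=\psi(\frac12\operatorname{Tr}_{E/F}\operatorname{tr}(s\beta))$.

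We use the Schrödinger model of the Weil representation of an unramified dual pair [Ku; MVW, Ch. 2 and 5]. For each datum it gives compatible representations of the groups $G_n$, hence a representation $\omega_\beta$ of $G$ on $L^2(X^k)$. It commutes with $\Gamma_\beta$ and has these properties:

- $m(g)$ acts by $\chi_\beta^{\operatorname{val}\det g}\omega_k(g)$. Here $\chi_\beta=1$ in case O and $\chi_\beta=(-1)^k$ in case U. In case Sp it is $1$ for split $\beta$ and $-1$ otherwise.
- $n(b)$ acts as multiplication by $\psi_\beta(x^*bx)$.
- $w_j$ acts by a Fourier transform in the $j$-th row which fixes the indicator function of $R^k$.

Since $\mathsf P\cap K$ and the $w_j$ generate $K$, the representation $\omega_\beta$ is admissible. For a representation $\tau$ of $\Gamma_\beta$, formula (1) defines $\theta_\beta(\tau)$.

In case O, let $\eta(g)=(-1)^{\operatorname{val}\operatorname{sn}(g)}$, where the spinor norm of the reflection in $a$ is $\langle a,a\rangle/2$. This character is trivial on $K$ and on the $n(b)$, and $\eta(m(g))=(-1)^{\operatorname{val}\det g}$.

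### 1.4. Statements

**Theorem 1.** *The irreducible admissible representations of $G$ are exactly the following, with $\sigma$ and $\tau$ irreducible.*

1. *The representations $\operatorname{Ind}_{G_\Lambda}^G\sigma$.*
2. *The theta lifts:*
   - *GL: $\chi^{\operatorname{val}\det}\otimes\theta_k(\tau)$, with $k\ge0$ and $\chi\in\mathbb C$, $|\chi|=1$;*
   - *Sp and U: $\theta_\beta(\tau)$;*
   - *O: $\theta_\beta(\tau)$ and $\eta\otimes\theta_\beta(\tau)$.*

*The only equivalences come from conjugating $(\Lambda,\sigma)$ by $G$ and $(\beta,\tau)$ by $\mathrm{GL}_k(R)$.*

*In cases Sp, O and U, every admissible representation is a direct sum of irreducible ones. In case GL the same holds with direct integrals over $\chi$ allowed. In particular, every admissible representation is of type I.*

By the Cartan decomposition, $KgK$ contains an element $\operatorname{diag}(\varpi^{\lambda_i})$ of $\mathrm{GL}(Y)$. Put $|g|=\sum|\lambda_i|$.

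**Corollary 2.** *The spherical functions of the irreducible unitary representations with a $K$-fixed vector are the indicator function of $K$ and the following.*

- *GL: $\chi^{\operatorname{val}\det g}q^{-k|g|/2}$, with $k\ge0$, $|\chi|=1$.*
- *Sp: $1$ and $(\pm q^{-m})^{|g|}$, with $m\ge1$.*
- *O: $(\pm q^{-m})^{|g|}$, with $m\ge0$.*
- *U: $(-q)^{-k|g|}$, with $k\ge0$.*

Let $\overline{\mathrm{GL}}$ be the group of continuous, Haar-measure-preserving $\mathbb F_q$-linear automorphisms of $\mathbb F_q((t))$. Neretin attaches to each irreducible unitary representation $\rho$ of this group a spherical character $z(\rho)\in[0,1]$. He conjectures that it is $0$ or a nonpositive power of the characteristic [N4, Conjecture 1.12].

**Corollary 3.** *The conjecture holds. More precisely, $z(\rho)\in\{0\}\cup\{q^{-k}:k\ge0\}$.*

**Method.** The main new device is a family of projections $\Phi(a)$, indexed by integral vectors, which exists in every admissible representation. Their relations force the spectrum of a central operator to be quantized. They then allow us to reconstruct the compact member of the dual pair.

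Several ideas come from earlier work. Weak limits at infinity are Olshanski's method [O1], and §3 parallels his treatment of groups acting on trees [O2]. The Möbius computation in §4.2 is modelled on Knop's tensor envelopes [Kn]. The passage to the Siegel parabolic in §5 follows the theory of low-rank representations of Howe and Li [H, Li].

## 2. Projections attached to vectors

Fix an admissible representation $(\pi,H)$.

### 2.1. Weak limits

Let $g\in G_{n+m}$. For $j\ge n$, let $g_j$ be obtained from $g$ by moving planes $n+1,\dots,n+m$ to positions $j+1,\dots,j+m$.

If $v,w\in H^N$ with $N\ge n$, then $\langle\pi(g_j)v,w\rangle$ is independent of $j\ge N$, because these $g_j$ are $K^N$-conjugate. Hence $\pi(g_j)$ converges weakly. The limit commutes with every element of $G$ that fixes $V_n$ pointwise.

For $n=0$, denote the limit by $\zeta(g)$. It is central in $\pi(G)''$ and depends only on $KgK$. Also $\zeta(g^{-1})=\zeta(g)^*$, and taking iterated limits gives $\zeta(g\oplus h)=\zeta(g)\zeta(h)$.

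Let $y_1,y_2,\dots$ be the standard basis of $Y$. Let $d_j\in\mathrm{GL}(Y)$ multiply $y_j$ by $\varpi^{-1}$ and fix the other basis vectors. Put
$$Z=\zeta(d_1),\qquad C=ZZ^*.$$
The matrix $\left(\begin{smallmatrix}1&\varpi^{-1}\\0&1\end{smallmatrix}\right)$ has elementary divisors $\varpi^{-1},\varpi$. So $\zeta$ takes the value $C$ on it.

### 2.2. Eichler transformations

Let $e$ be isotropic, $a\perp e$, and let $c\in E$ satisfy $c+\epsilon\bar c=\langle a,a\rangle$. Such a $c$ always exists. The map
$$T(e,a,c)x=x+\langle x,e\rangle a-\epsilon\langle x,a\rangle e-\epsilon c\langle x,e\rangle e$$
is an isometry. For integral $a\in V_{j-1}$ choose $c\in R$, independently of $j$ and with $c=0$ if $a$ is isotropic. Put $T_j(a)=T(e_j,a,c)$.

Let $\lambda_0=\varpi^{-1}$; in case GL let $\lambda_0$ be either $(\varpi^{-1},0)$ or $(0,\varpi^{-1})$. Then $T_2(\lambda_0e_1)$ is $K$-conjugate to the elementary matrix above. Therefore
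$$\zeta(T_2(\lambda_0e_1))=C.\tag{2}$$

Let $\Lambda$ be an integral lattice of level $n$. The formula shows that $T_j(a)\in Q_\Lambda$ for $a\in\Lambda_n$ and $j>n$. Clearly $K^n\subset Q_\Lambda$.

Put $W=\operatorname{span}(e_j:j>n)$. Let $U_n$ be the group of $u\in G$ that fix $W$ pointwise and satisfy $(u-1)V_n\subset W$. For $j>n$ write
$$uf_j\equiv f_j+\epsilon a_j(u)\pmod W,\qquad a_j(u)\in V_n .$$
The sequence $(a_j(u))_j$ is additive in $u$. For $u=T_j(a)$ it has the single entry $a$, in position $j$.

If $u\in U_n\cap G_\Lambda$, all $a_j(u)$ lie in $\Lambda_n$. If they all vanish, then $u$ preserves $V_n^\perp$, so it fixes $V_n$ pointwise and lies in $K^n$. Thus
$$\text{elements of }U_n\cap G_\Lambda\text{ with the same sequence differ by an element of }K^n.\tag{3}$$

**Lemma 4.** *The group $D$ generated by $K^n$ and the $T_j(a)$, with $a\in\Lambda_n$ and $j>n$, contains $Q_\Lambda\cap G_n$.*

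*Proof.* By (3), $D$ contains $U_n\cap G_\Lambda$. Let $g\in Q_\Lambda\cap G_n$, and let $a_1,\dots,a_{2n}$ be an $R$-basis of $\Lambda_n$.

There is $u\in U_n$ with $ua_i=a_i+e_{n+i}$. Indeed, take the product of transformations $T(e_{n+i},-\epsilon a_i^\vee,c_i)$, where $a_i^\vee\in V_n$ satisfies $\langle a_l,a_i^\vee\rangle=\delta_{li}$. Put $g_1=ugu^{-1}$.

Since $u\Lambda_n\subset\Lambda$, the $V_n$-component of $u^{-1}\Lambda^\vee$ lies in $\Lambda^\vee$. Hence $(g_1-1)\Lambda^\vee\subset u\Lambda_n\subset\Lambda$, so $g_1\in Q_\Lambda$. As $g$ normalizes $U_n$, we get $g_1g^{-1}\in U_n\cap G_\Lambda\subset D$.

Next put $u'=\prod_i w_{n+i}T_{n+i}(-a_i)w_{n+i}^{-1}\in D$. It maps each $a_i+e_{n+i}$ into $V_n^\perp$. So $g_2=u'g_1u'^{-1}\in G_\Lambda$ satisfies
$$(g_2-1)V\subset u'uV_n\subset V_n^\perp .$$
An isometry with this property fixes $V_n$ pointwise. Hence $g_2\in K^n$, and so $g_1$ and $g$ lie in $D$. ∎

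### 2.3. The projections

For integral $a$, define $\Phi(a)$ as the weak limit of $\pi(T_j(a))$ as $j\to\infty$. By (3) it does not depend on the choice of $c$. Moreover
$$\pi(g)\Phi(a)\pi(g)^{-1}=\Phi(ga).$$
Let $H_\Lambda$ be the space of $Q_\Lambda$-fixed vectors and $P_\Lambda$ the projection onto it.

**Proposition 5.** *Let $\Lambda$ be an integral lattice.*

(a) *The $\Phi(a)$, $a\in\Lambda$, are commuting orthogonal projections. For $a,b\in\Lambda$ and $r,s\in R$ we have $\Phi(a)\Phi(b)\le\Phi(ra+sb)$.*

(b) *$P_\Lambda=\inf_{a\in\Lambda}\Phi(a)$. Hence $P_\Lambda P_{\Lambda'}=P_{\Lambda+\Lambda'}$ whenever $\Lambda+\Lambda'$ is integral.*

(c) *The union of the spaces $H_\Lambda$ is dense.*

*Proof.* (a) Let $a_1,\dots,a_m\in\Lambda$, let $n$ be large, and let $v,w\in H^n$. Then
$$\langle\Phi(a_1)\cdots\Phi(a_m)v,w\rangle=\langle\pi(T_{n+1}(a_1)\cdots T_{n+m}(a_m))v,w\rangle.\tag{4}$$
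Indeed, the indices on the right may be replaced by any distinct indices greater than $n$, and then sent to infinity one at a time.

Consider the copy of $\mathrm{GL}_m(R)$ in $K^n$ that acts on $f_{n+1},\dots,f_{n+m}$ and dually on $e_{n+1},\dots,e_{n+m}$. It normalizes $U_n\cap G_\Lambda$ and acts on sequences by linear substitutions. By (3), the product $\Phi(a_1)\cdots\Phi(a_m)$ is therefore unchanged by invertible $R$-linear substitutions of $(a_1,\dots,a_m)$.

Now use $\Phi(0)=1$ and the substitutions
$$(a,a)\sim(a,0),\qquad(a,b)\sim(b,a),\qquad(a,b,ra+sb)\sim(a,b,0).$$
Since an idempotent contraction is an orthogonal projection, (a) follows.

(b) Let $P$ be the infimum. Clearly $P_\Lambda\le P$. For large $n$, the group $K^n$ preserves $\Lambda$, so it commutes with $P$. Hence the spaces $PH\cap H^n$ have dense union in $PH$.

If $v\in PH\cap H^n$, then (4) shows that $T_j(a)$ fixes $v$ for $a\in\Lambda_n$ and $j>n$. By Lemma 4, $Q_\Lambda\cap G_n$ fixes $v$. We may increase $n$, so $v\in H_\Lambda$. The product formula follows from (a).

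(c) Let $v\in H^n$ and $\Lambda(r)=\varpi^r(L\cap V_n)\oplus L^n$. By (a) and (b),
$$P_{\Lambda(r)}v=\prod_{i\le n}\Phi(\varpi^re_i)\Phi(\varpi^rf_i)\,v.$$
For each vector $a$ in this product, $\|v-\Phi(a)v\|^2=\langle v-\pi(T_{n+1}(a))v,v\rangle$. This tends to $0$ as $r\to\infty$, by continuity on $G_{n+1}$. ∎

Since $C$ is central, it suffices to treat separately the cases where $C=0$ and where $C$ is injective.

## 3. The case C = 0

**Lemma 6.** *Suppose $C=0$. If $\Lambda$ and $\Lambda'$ are integral and $\Lambda+\Lambda'$ is not, then $P_{\Lambda'}P_\Lambda=0$.*

*Proof.* There are $a\in\Lambda$ and $b\in\Lambda'$ with $\lambda=\langle a,b\rangle\notin R$. Take $n$ large and $i>j>n$. Since $T_i(a)b=b-\bar\lambda e_i$, we have
$$T_i(a)T_j(b)T_i(a)^{-1}=T(e_j,-\bar\lambda e_i,0)\,T_j(b)=T_i(\epsilon\lambda e_j)\,T_j(b).$$
Let $v\in H_\Lambda$. It is fixed by $T_i(a)$, so letting $i\to\infty$ gives
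$$\|\Phi(b)v\|^2=\langle\pi(T_j(b))v,v\rangle=\langle\pi(T_j(b))v,\Phi(\lambda e_j)v\rangle.$$
The module $R\lambda$ contains some $\lambda_0$ as in (2). Hence
$$\|\Phi(\lambda e_j)v\|^2\le\|\Phi(\lambda_0e_j)v\|^2=\langle Cv,v\rangle=0.\tag{5}$$
Thus $\Phi(b)v=0$, and so $P_{\Lambda'}v=0$. ∎

Suppose $C=0$. Put $H_\Lambda^\circ=H_\Lambda\ominus\sum_{\Lambda'\supsetneq\Lambda}H_{\Lambda'}$, where the sum is over integral lattices. These spaces are pairwise orthogonal by Proposition 5(b) and Lemma 6. They span $H$, by Proposition 5(c) and induction on $|\Lambda^\vee/\Lambda|$. The group $G$ permutes them. Therefore $\pi$ is a direct sum of representations $\operatorname{Ind}_{G_\Lambda}^G\sigma$.

Conversely, consider such an induced representation. It is a sum of fibres indexed by the lattices $\Lambda'\in G\Lambda$. It is continuous and admissible, because $Q_{\Lambda'}$ meets every $G_n$ in an open subgroup and contains some $K^n$.

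Here $\Phi(a)$ is the projection onto the fibres with $a\in\Lambda'$. To see this, note first that if $a\in\Lambda'$, then $T_j(a)\in Q_{\Lambda'}$ for large $j$. In the other direction, suppose $T_j(a)\Lambda'=\Lambda''$ for some fixed $\Lambda''$ and arbitrarily large $j$. Then $T_j(a)f_j=f_j+\epsilon a-ce_j$ lies in $\Lambda''$, which gives $a\in\Lambda''$. So $T_j(a)$ preserves $\Lambda''$, and $\Lambda'=\Lambda''\ni a$. Hence $\Phi(a)$ vanishes on all other fibres.

It follows that $P_{\Lambda'}$ projects onto the fibres indexed by lattices containing $\Lambda'$. Thus the representation determines the orbit $G\Lambda$. It also determines $\sigma$, as the representation on $H_\Lambda$. Every self-intertwiner preserves this fibre, so the representation is irreducible when $\sigma$ is. Finally, the identity $\|\Phi(\lambda_0e_j)v\|^2=\langle Cv,v\rangle$ used in (5), applied to $v$ in a fibre and $j$ large, shows that $C=0$.

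This proves the part of Theorem 1 with $C=0$.

## 4. The general linear group

In this section we are in case GL.

### 4.1. Intervals

The integral lattices are the $A\oplus B^\vee$, where $A\subset B$ are lattices in $Y$ and $B^\vee\subset(0,1)V$ is dual to $B$. We index them by the intervals $I=[A,B]$ in the ordered set of lattices of $Y$. The group $Q_I$ consists of the elements that preserve $A$ and $B$ and act trivially on $B/A$. Proposition 5(b) becomes
$$P_IP_J=P_{I\cap J}\quad\text{if }I\cap J\ne\emptyset.\tag{6}$$

We also need **homogeneity**: every isomorphism $B/A\to B'/A'$ is induced by some $g\in G$ with $gA=A'$ and $gB=B'$. This holds because any two surjections from $\mathcal O^n$ onto a finite module $M$ differ by an element of $\mathrm{GL}_n(\mathcal O)$. To check that, lift a fixed minimal generating set of $M$ and complete it to a basis by vectors in the kernel. Every finite module occurs as some $B/A$.

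Consequently an isomorphism of quotients determines a unitary map $H_I\to H_{I'}$, namely $\pi(g)$ for any $g$ inducing it. Write $\ell(M)$ for the length of $M$, and $r(M)$ for its minimal number of generators.

**Lemma 7.** *Let $I=[A,B]$ and $J=[A',B']$ satisfy $A'\cap B=A$ and $A'+B=B'$. Let $\kappa:H_J\to H_I$ come from the natural isomorphism $B'/A'\cong B/A$. Then $P_Iv=Z^{\ell(B'/B)}\kappa v$ for $v\in H_J$.*

*Proof.* The case $B'=B$ is trivial. Suppose $\ell(B'/B)=1$. Then $B'/A=B/A\oplus A'/A$, with $A'/A$ simple. By homogeneity, an element of $Q_I$ carries $J$ to $d_jI$, where $j$ is large. So we may assume $J=d_jI$. Then $\kappa^{-1}=\pi(d_j)$, and $P_I\pi(d_j)=Z$ on $H_I$ by §2.1.

In general choose $B\subsetneq B''\subsetneq B'$ and put $J''=[A'\cap B'',B'']$. This is the intersection of $[A,B'']\supset I$ with $[A'\cap B'',B']\supset J$. By (6), $P_IP_J=P_IP_{J''}P_J$. Apply induction to the pairs $(I,J'')$ and $(J'',J)$. ∎

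For the rest of §4, assume that $C$ is injective. Write $Z=\chi z$, where $z=C^{1/2}$ and $\chi$ is a central unitary operator. Replace $\pi(g)$ by $\chi^{\operatorname{val}\det g}\pi(g)$. This changes neither $\pi|_K$ nor the $P_I$, and now $Z=z$.

Using the unitary maps above, identify the spaces $H_I$ whose quotient is identified with $M$ with a single space $H(M)$. Inclusions of intervals give the following structure, compatibly with composition.

- A submodule $S\subset M$ gives a subspace $H(S)\subset H(M)$. Let $\operatorname{res}_S$ be the projection onto it.
- A surjection $\alpha:M\to N$ gives an isometry $\alpha^\sharp:H(N)\to H(M)$.

Let $\alpha_S:S\to\alpha S$ be the restriction of $\alpha$. Then
$$\operatorname{res}_S\,\alpha^\sharp=z^{\ell(\ker\alpha/\ker\alpha_S)}\,\alpha_S^\sharp\,\operatorname{res}_{\alpha S}.\tag{7}$$
To prove this, write $M=B/A$, $N=B/A'$ and $S=D/A$. Insert first $P_{[A,D+A']}$ and then $P_{[D\cap A',D+A']}$ between the factors, and use (6). This gives
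$$P_{[A,D]}P_{[A',B]}=P_{[A,D]}P_{[A',D+A']}=P_{[D\cap A',D]}P_{[A',D+A']}.$$
Lemma 7 now yields (7).

Put $H^\circ(M)=H(M)\ominus\sum_{S\subsetneq M}H(S)$. By (6),
$$H(M)=\bigoplus_{S\subset M}H^\circ(S).$$
Write $v_S$ for the components of a vector $v$. For $N'\subsetneq N$, the map $\alpha^\sharp$ sends $H(N')$ into $H(\alpha^{-1}N')$. Therefore
$$(\alpha^\sharp v)_M=(\alpha^\sharp v_N)_M.\tag{8}$$

### 4.2. Quantization

**Lemma 8.** *For a surjection $\alpha:M\to N$ and $v\in H^\circ(N)$,*
$$\|(\alpha^\sharp v)_M\|^2=\Big\langle\prod_{i=r(N)}^{r(M)-1}(1-q^iC)\,v,\ v\Big\rangle.$$

*Proof.* By (7), $\|\operatorname{res}_S\alpha^\sharp v\|^2$ equals $\langle C^{\ell(M/S)}v,v\rangle$ if $\alpha S=N$, and is zero otherwise. Möbius inversion on the lattice of submodules shows that the left side of the lemma is $\langle c(C)v,v\rangle$, where
$$c(t)=\sum_{S:\ \alpha S=N}\mu(S,M)\,t^{\ell(M/S)}.$$

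For large $m$, fix a surjection $\mathcal O^m\to N$ and lift it to $M$ uniformly at random. The lift has image inside $S$ with probability $|M/S|^{-m}$ if $\alpha S=N$, and with probability $0$ otherwise. So $c(q^{-m})$ is the probability that the lift is onto, whichever surjection was fixed.

By Nakayama's lemma, a uniformly random map $\mathcal O^m\to M$ is onto with probability $\prod_{0\le i<r(M)}(1-q^{i-m})$. The same formula holds for $N$. Hence $c(t)=\prod_{i=r(N)}^{r(M)-1}(1-q^it)$ for infinitely many $t$, and therefore identically. ∎

Apply the lemma to $M=N\oplus(\mathcal O/\varpi)^s$ for all $s$. Every $t$ in the spectrum of $C$ on $H^\circ(N)$ then satisfies
$$\prod_{i=r(N)}^{m}(1-q^it)\ge0\quad\text{for all }m\ge r(N).$$
If $t>0$, take the least $m\ge r(N)$ with $q^mt\ge1$. The inequality forces $q^mt=1$.

By Proposition 5(c), **$H$ is the direct sum of the eigenspaces $C=q^{-k}$, $k=0,1,2,\dots$. On the $k$-th eigenspace, $H^\circ(N)=0$ whenever $r(N)>k$.**

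From now on assume $C=q^{-k}$. For $r(M)\le k$, let $\operatorname{sur}(M)$ be the number of surjections $\mathcal O^k\to M$, and put $p_M=\operatorname{sur}(M)/|M|^k$. By Lemma 8, the formula
$$j_\alpha v=(p_N/p_M)^{1/2}(\alpha^\sharp v)_M$$
defines an isometry $H^\circ(N)\to H^\circ(M)$. By (8), $j_\alpha j_{\alpha'}=j_{\alpha'\alpha}$.

Now let $\alpha:M\to N$ be any surjection, $v\in H(N)$, and $S\subset M$ with $r(S)\le k$. Formulas (7) and (8) give
$$(\alpha^\sharp v)_S=|\ker\alpha|^{-k/2}\Big(\frac{\operatorname{sur}(S)}{\operatorname{sur}(\alpha S)}\Big)^{1/2}j_{\alpha_S}v_{\alpha S}.\tag{9}$$

### 4.3. Duality

Put $\Gamma=\mathrm{GL}_k(\mathcal O)$. We identify each lattice of $Y$ with its closure in $X$.

Let $(\rho,\mathcal E)$ be a unitary representation of $\Gamma$, and let $\xi\in\mathcal E$ be fixed by an open subgroup. Write $x_{\rm top}$ for the top $k\times k$ block of $x$. Define
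$$\varphi_\xi(x)=\begin{cases}\rho(x_{\rm top})^{-1}\xi&\text{if }x\text{ has integral entries and }x_{\rm top}\in\Gamma,\\0&\text{otherwise.}\end{cases}\tag{10}$$
This is a locally constant element of $\theta_k(\rho)$. It takes the value $\xi$ at $x_0=\binom{1_k}{0}$.

**Proposition 9.** *The commutant of $\omega_k(G)$ is generated by $\Gamma$. Hence the $\theta_k(\tau)$, for $\tau$ irreducible, are irreducible and pairwise inequivalent.*

*Consequently, every intertwiner $\theta_k(\rho)\to\theta_k(\rho')$ comes from an intertwiner $\rho\to\rho'$, and every subrepresentation of $\theta_k(\rho)$ comes from a subrepresentation of $\rho$.*

*Proof.* Consider functions of finitely many rows, multiplied by the indicator function of integrality of the remaining rows. Testing on these shows that $\omega_k$ is admissible, that $Z=q^{-k/2}$, and that:

- for $a\in Y$, $\Phi(a)$ averages over translations by $(\mathcal Oa)^k$;
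- for a covector $a'$, $\Phi(a')$ multiplies by the indicator function of $\{a'(x)\in\mathcal O^k\}$.

So $H_{[A,B]}$ is the space of functions on $(B/A)^k$. The space $H^\circ(M)$ consists of the functions on the set of surjections $\mathcal O^k\to M$.

Let $\Psi$ commute with $G$. It acts on every $H^\circ(M)$, commuting with $\operatorname{Aut}M$ and with the maps $j_\alpha$. For $M_s=(\mathcal O/\varpi^s)^k$, the space $H^\circ(M_s)$ is the regular bimodule of $\mathrm{GL}_k(\mathcal O/\varpi^s)$. On it, $\Psi$ therefore agrees with an element $\Psi_s$ of the group algebra of this quotient of $\Gamma$.

Regard $\Psi_s$ as a locally constant density on $\Gamma$, acting on $L^2(X^k)$. Then $\|\Psi_s\|\le\|\Psi\|$. Every $S$ with $r(S)\le k$ and $\varpi^sS=0$ is a quotient of $M_s$. Using the isometries $j_\alpha$, we get $\Psi=\Psi_s$ on $H^\circ(S)$. Hence $\Psi=\Psi_s$ on $H_{[A,B]}$ whenever $\varpi^sB\subset A$. So $\Psi_s\to\Psi$ strongly.

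The remaining assertions follow from the Peter–Weyl theorem, since $\theta_k(\tau)\neq0$ by (10). ∎

### 4.4. Reconstruction

**Proposition 10.** *If $Z=q^{-k/2}$, then $\pi\cong\theta_k(\rho)$ for a unitary representation $\rho$ of $\Gamma$.*

*Proof.* Let $\mathcal E$ be the Hilbert direct limit of the spaces $H^\circ(\mathcal O^k/D)$ under the maps $j_\alpha$, where $D$ runs over the open submodules of $\mathcal O^k$.

Each surjection $x:\mathcal O^k\to S$ onto a finite module gives an isometry $j_x:H^\circ(S)\to\mathcal E$, and $j_xj_\alpha=j_{\alpha x}$. The rule $\rho(\gamma)j_x=j_{x\gamma^{-1}}$ defines a unitary representation of $\Gamma$. It is continuous, because the image of $j_x$ is fixed by an open subgroup.

For $v\in H_{[A,B]}$ and $x\in B^k$, let $\dot x:\mathcal O^k\to B/A$ be the reduction of $x$, and let $S$ be its image. Put
$$(\mathcal Wv)(x)=\operatorname{vol}(A)^{-k/2}\operatorname{sur}(S)^{-1/2}\,j_{\dot x}v_S,\tag{11}$$
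and put $\mathcal Wv=0$ outside $B^k$. Then
$$\|\mathcal Wv\|^2=\sum_{r(S)\le k}\|v_S\|^2=\|v\|^2 .$$

The function $\mathcal Wv$ is clearly unchanged when $B$ is enlarged. By (9), it is unchanged when $A$ is shrunk. So $\mathcal W$ extends to an isometry on $H$.

Its image satisfies (1). It intertwines the actions of $G$, since $\operatorname{vol}(gA)=|\det g|\operatorname{vol}(A)$. By Proposition 9, the image is $\theta_k(\rho')$ for a subrepresentation $\rho'\subset\rho$. The values (11) span a dense subspace of $\mathcal E$, so $\rho'=\rho$. ∎

Now undo the twist of §4.1. By Proposition 9, the unitary operator $\chi$ acts on the multiplicity spaces of $\rho$. The spectral theorem gives the decomposition asserted in Theorem 1.

On $\chi^{\operatorname{val}\det}\otimes\theta_k(\tau)$, with $\chi$ a scalar, we have $Z=\chi^{-1}q^{-k/2}$. This determines $k$ and $\chi$, and Proposition 9 then determines $\tau$. Theorem 1 is proved in case GL.

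We need one further consequence of (7).

**Lemma 11.** *If $C=q^{-k}$, the von Neumann algebra generated by the $P_I$ contains $\pi(K)$.*

*Proof.* Let $g\in K$ preserve an interval $I$, and let it induce $\gamma$ on the quotient $M$. Embed $I$ in an interval with quotient $M\oplus M$, as the first summand.

Let $\Pi_1,\Pi_2$ be the projections corresponding to the two summands. Let $\Pi,\Pi'$ be the projections onto the images of $\alpha^\sharp,\alpha'^\sharp$, where
$$\alpha(m_1,m_2)=\gamma m_1+m_2,\qquad\alpha'(m_1,m_2)=m_1+m_2 .$$
All four projections have the form $P_J$. Four applications of (7) give
$$\Pi_1\Pi\,\Pi_2\Pi'\,\Pi_1=z^{4\ell(M)}\gamma^\sharp P_I=z^{4\ell(M)}\pi(g)^{-1}P_I .$$
The intervals preserved by $g$ are cofinal, so we may let $P_I$ increase to $1$. ∎

## 5. Symplectic, orthogonal and unitary groups

Assume that $C$ is injective, and let $q_E$ be the order of the residue field of $E$. The restriction of $\pi$ to $\mathrm{GL}(Y)$ is admissible and has the same $Z$. By §4.2 we may assume $C=q_E^{-k}$.

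Since $w_1d_1w_1^{-1}=d_1^{-1}$, the operator $Z$ is self-adjoint. So we may assume $Z=\chi q_E^{-k/2}$ with $\chi=\pm1$. In case O we twist by $\eta$, if necessary, to arrange $\chi=1$.

For an interval $I=[A,B]$ in $Y$, let $B^\vee\subset Y'$ be dual to $B$. Then $\Lambda=A\oplus B^\vee$ is an integral lattice in $V$.

The projection $P_I$ for $\mathrm{GL}(Y)$ equals the projection $P_\Lambda$ for $G$. Indeed, up to the signs of $a$ and $a'$, the transvections defining $P_I$ are $T_j(a)$ for $a\in A$ and $w_jT_j(a')w_j^{-1}$ for $a'\in B^\vee$. Their weak limits are $\Phi(a)$ and $\Phi(a')$, so Proposition 5 applies.

### 5.1. The parabolic subgroup determines the representation

**Lemma 12.** *If $C=q_E^{-k}$, then $\pi(\mathsf P)''=\pi(G)''$.*

*Proof.* Let $\mathcal A$ be the von Neumann algebra generated by all the $\Phi(a)$. Every $T_j(a)$ lies in $\mathsf P$, so $\mathcal A\subset\pi(\mathsf P)''$. Since $\pi(G)$ normalizes $\mathcal A$, the subgroup
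$$G'=\{g\in G:\pi(g)\in\mathcal A\}$$
is normal. By Lemma 11 it contains all finitary permutations of the hyperbolic planes.

Let $h\in K$, and let $h_j$ be a copy of $h$ moved beyond the first $j$ planes. Then $hh_j^{-1}$ is the commutator of $h$ with a permutation, so it lies in $G'$. By admissibility $\pi(h_j)\to1$ strongly. Hence $K\subset G'$. The Iwasawa decomposition $G=\mathsf PK$ finishes the proof. ∎

Applying the lemma to a direct sum shows that every $\mathsf P$-intertwiner between representations with $C=q_E^{-k}$ is a $G$-intertwiner.

### 5.2. The unipotent radical

Write $b(y,y')=y'^*by$. With $\Lambda$ as above, $n(b)\in G_\Lambda$ if $b(A,B)\subset R$, and $n(b)\in Q_\Lambda$ if $b(B,B)\subset R$.

Let $\mathcal S(M)$ be the group of $(-\epsilon)$-hermitian forms $M\times M\to E/R$, required to be alternating in case O. Every such form on $B/A$ comes from some $b$. To see this, pull it back to a free module and lift its Gram matrix. In case U, lifting the diagonal entries uses the surjectivity of the trace $R\to\mathcal O$.

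We therefore obtain an action $\nu_M$ of $\mathcal S(M)$ on $H(M)$. It is compatible with restricting forms to submodules and with pulling them back along surjections. In particular it preserves the decomposition into the $H^\circ(S)$ and is compatible with the $j_\alpha$.

Pass to the limit as in Proposition 10. We get a representation $\nu$ of the discrete group $\mathcal S(R^k)$ on $\mathcal E$, satisfying
$$\rho(\gamma)\nu(s)\rho(\gamma)^{-1}=\nu(\gamma^{*-1}s\gamma^{-1}),\qquad\gamma\in\Gamma=\mathrm{GL}_k(R).\tag{12}$$

Given $b$ and $B$, we can shrink $A$ until $b(A,B)\subset R$. Then (11) shows that $\pi|_{\mathsf P}$ is realized on the space of $\theta_k(\rho)$ by
$$\pi(m(g))=\chi^{\operatorname{val}\det g}\omega_k(g),\qquad \pi(n(b))\varphi(x)=\nu(x^*bx)\varphi(x).\tag{13}$$

The characters of $\mathcal S(R^k)$ are exactly the $\psi_\beta$ with $\beta$ even. Indeed, each character extends to $\mathrm{Mat}_k(E/R)$, so it has the form
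$$s\mapsto\psi(\operatorname{Tr}_{E/F}\operatorname{tr}(sc))=\psi_{c-\epsilon c^*}(s),\qquad c\in\mathrm{Mat}_k(R).$$
Nondegeneracy of the trace pairing makes $\beta$ unique. Thus $\nu$ has a spectral measure on the compact set of even matrices.

**Lemma 13.** *This spectral measure is carried by the data $\beta$ of rank $k$ with $\chi_\beta=\chi$.*

*Proof.* Let $b$ be supported in the first $m$ coordinates. By (13), $\zeta(n(b))$ acts on the values of functions by the operator $\int\nu(x^*bx)\,dx$, where the integral is over $\mathrm{Mat}_{m\times k}(R)$. If $\zeta(n(b))$ is a scalar, the functions (10) show that this operator is the same scalar. Then
$$\zeta(n(b))=\int\psi_\beta(x^*bx)\,dx\quad\text{for almost every }\beta.\tag{14}$$

First take $n(b)=T_2(\varpi^{-1}e_1)$. By (2), with $x_1,x_2$ row vectors,
$$q_E^{-k}=\iint_{R^k\times R^k}\psi\big(\operatorname{Tr}_{E/F}(\varpi^{-1}x_2\beta x_1^*)\big)\,dx_1dx_2=q_E^{-\operatorname{rank}(\beta\bmod\varpi)}.$$
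So $\beta\in\mathrm{GL}_k(R)$. This settles case O.

In cases Sp and U, let $\delta\in R^\times$ satisfy $\bar\delta=-\epsilon\delta$. Let $b$ have the single nonzero entry $b_{11}=\varpi^{-1}\delta$. The Cartan decomposition of $G_1$ gives $n(b)\in Kd_1K$. So (14) reads
$$Z=\int_{R^k}\psi\big(\tfrac12\operatorname{Tr}_{E/F}(\varpi^{-1}\delta\,x\beta x^*)\big)\,dx.\tag{15}$$

In case Sp with $q$ odd, multiplying $\delta$ by a nonsquare unit multiplies this Gauss sum by $(-1)^k$. Since $Z\ne0$, $k$ is even. In case Sp with $q$ even, $\beta\bmod\varpi$ is alternating and invertible, so $k$ is again even.

Thus $\beta$ is a datum. Formula (15) also computes $Z$ for $\omega_\beta$, where its value is $\chi_\beta q_E^{-k/2}$. Hence $\chi_\beta=\chi$. ∎

### 5.3. End of the proof of Theorem 1

There are finitely many orbits of data of rank $k$. By (12), Lemma 13 and Mackey's imprimitivity theorem, $(\rho,\nu)$ is a direct sum, over these orbits, of systems induced from representations $\tau_\beta$ of $\Gamma_\beta$.

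The system induced from $(\beta,\tau)$ acts on square-integrable functions $h$ on $\Gamma$ satisfying $h(\gamma_0\gamma)=\tau(\gamma_0)h(\gamma)$ for $\gamma_0\in\Gamma_\beta$. Here $\rho$ is right translation, and $\nu(s)$ is multiplication by $\psi_\beta(\gamma^{*-1}s\gamma^{-1})$. The formula
$$\varphi(x)(\gamma)=\varphi_0(x\gamma^{-1})$$
identifies $\theta_\beta(\tau)|_{\mathsf P}$ unitarily with the corresponding representation (13). By Lemma 12,
$$\pi\cong\bigoplus_\beta\theta_\beta(\tau_\beta).$$
Each $\tau_\beta$ is a direct sum of irreducible representations, because $\Gamma_\beta$ is compact.

It remains to compute intertwiners. The value of $Z$ separates different ranks, separates the two series, and detects the twist by $\eta$. So consider an intertwiner $\theta_\beta(\tau)\to\theta_{\beta'}(\tau')$ between representations with the same $Z$.

By Proposition 9, it comes from a $\Gamma$-intertwiner $t$ of the induced representations. Apply its commutation with $n(b)$ to the functions (10), and evaluate at $x_0$. Since $x_0^*bx_0$ runs over all of $\mathcal S(R^k)$, the map $t$ also intertwines the actions $\nu$.

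By Mackey's theorem, the space of such $t$ is zero if $\beta$ and $\beta'$ lie in different orbits. If $\beta=\beta'$, it is $\operatorname{Hom}_{\Gamma_\beta}(\tau,\tau')$. The representations $\theta_\beta(\tau)$ are nonzero by (10). So they are irreducible for irreducible $\tau$, and the only equivalences are those stated. Together with §§3–4, this proves Theorem 1. ∎

## 6. Proofs of the corollaries

**Corollary 2.** The space $\bigcup H^n$ is $G$-invariant. So an irreducible representation with a $K$-fixed vector is admissible.

We have $Q_L=K$. By §3, the only spherical member of the lattice series is $\ell^2(G/K)$, whose spherical function is the indicator function of $K$.

By §4.3, the $K$-fixed vectors in $L^2(X^k)$ are the multiples of the indicator function of the integral matrices. So a theta lift is spherical exactly when $\tau$ is trivial. Under $\omega_k$, the matrix coefficient of this vector at $\operatorname{diag}(\varpi^{\lambda_i})$ is $q^{-k\sum|\lambda_i|/2}$, with $q^2$ in place of $q$ in case U. Inserting $\chi$, $\chi_\beta$ and $\eta$ gives the list. ∎

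**Corollary 3.** Take $F=\mathbb F_q((\varpi))$. As a topological $\mathbb F_q$-vector space, $X$ is isomorphic to $\mathbb F_q((t))$: both are the sum of a countable product and a countable direct sum of copies of $\mathbb F_q$. Thus $\mathrm{GL}(\infty,F)$ embeds in the group $\overline{\mathrm{GL}}{}^\circ$ of all continuous linear automorphisms, in which $\overline{\mathrm{GL}}$ is open.

A base of neighbourhoods of the identity consists of the groups $Q$ that preserve compact open subspaces $A\subset B$, taken from a fixed exhausting chain, and act trivially on $B/A$.

We use the following description of $z(\rho)$ from [N4, Theorem 1.5 and §1.7]. Suppose $g\in\overline{\mathrm{GL}}$ satisfies two conditions:

- the relation $\{(x+A,gx+A):x\in B\cap g^{-1}B\}$ on $B/A$ is the identity;
- the image of $gA$ in $X/B$ has dimension one.

Then the compression of $\rho(g)$ to the $Q$-fixed vectors is the scalar $z(\rho)$.

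For large $n$, both $A$ and $B$ are products of a subspace of $F^n$ with $\prod_{j>n}\mathcal O$. This has two consequences.

First, $Q$ contains some $K^n$. So the representation of $\overline{\mathrm{GL}}{}^\circ$ induced from $\rho$ restricts to an admissible representation $\pi$ of $\mathrm{GL}(\infty,F)$.

Second, $g=d_jd_{j+1}^{-1}\in\overline{\mathrm{GL}}$ satisfies both conditions for all large $j$. So $\rho(d_jd_{j+1}^{-1})\to z(\rho)$ weakly.

On the other hand, $\pi(d_jd_{j+1}^{-1})\to C$ weakly. Since the induced representation contains $\rho$ on restriction to $\overline{\mathrm{GL}}$, the number $z(\rho)$ is an eigenvalue of $C$. By §4.2 it is $0$ or $q^{-k}$. ∎
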